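\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Om{\Omega}
\def\eps{\varepsilon}
\def\PP{\mathcal M^+}
\def\BB{\mathcal B}
\def\lm{\lambda_{\max}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On the uniqueness problem for viscosity solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Dirichlet problem for a uniformly elliptic equation $F(D^2u,z)=0$, with $F$ H\"older continuous in $z$, can have more than one viscosity solution. This gives a negative answer to the question left open by the comparison theorems of Jensen and of Ishii and Lions.
\end{abstract}

\maketitle

\section*{Introduction}
Let $\Om$ be a ball in $\R^n$. Let $F(M,z)$ be a continuous function of a symmetric matrix $M$ and a point $z$, with $F(0,z)=0$, which is \textit{uniformly elliptic}: for some $c_F,C_F>0$,
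\begin{equation}\label{ell}
c_F\tr N\leq F(M+N,z)-F(M,z)\leq C_F\tr N\quad\text{whenever } N\geq0.
\end{equation}
A continuous function $u$ is a \textit{viscosity subsolution} of $F(D^2u,z)=0$ if $F(D^2\varphi(z),z)\geq0$ whenever a $C^2$ function $\varphi$ touches $u$ from above at $z$. Supersolutions are defined symmetrically, and a solution is both. Solutions with given continuous boundary values always exist, see \cite{CKLS,JS}. The basic question is whether they are unique. It arises, for example, for the Isaacs equations of stochastic differential games. The dependence on $z$ is usually measured by
\begin{equation}\label{hol}
|F(M,z)-F(M,z')|\leq C|z-z'|^\alpha\Vert M\Vert,
\end{equation}
or by the same condition with a general modulus of continuity.

Jensen \cite{J} proved uniqueness for $F$ independent of $z$. In 1990 Ishii and Lions \cite{IL} obtained the following:
\begin{theorem}\label{ILthm}
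Assume \eqref{ell}, and \eqref{hol} with $\alpha>\frac12$. If a subsolution lies below a supersolution on $\partial\Om$, then it does so in $\Om$. Consequently the Dirichlet problem has exactly one solution for each continuous boundary function.
\end{theorem}
Krylov \cite{K} reached exponents slightly below $\frac12$ for Isaacs equations. If $F$ is convex in $M$, then any modulus of continuity suffices, because solutions lie in $W^{2,n}_{loc}$, see \cite{CC,CCKS}.

Some regularity in $z$ is needed. Nadirashvili \cite{N} found a linear equation with measurable coefficients for which uniqueness fails, see also \cite{S2}. By the result just quoted, no linear example can have continuous coefficients. To our knowledge the following problem has therefore remained open, both for general moduli and for small H\"older exponents:

{\it Are viscosity solutions of the Dirichlet problem unique for every uniformly elliptic $F$ which depends continuously on $z$?}

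We show that the answer is negative, even under \eqref{hol}:

\begin{theorem}[Main Result]
Let $n\geq24$ and $\alpha=\frac1{97}$. There is an $F$ satisfying \eqref{ell}, \eqref{hol} and $F(0,z)=0$ such that $F(D^2u,z)=0$ has two different viscosity solutions in $C(\overline\Om)$ which agree on $\partial\Om$.
\end{theorem}

We construct a solution, and a subsolution which violates comparison with it, and we verify the equation only outside a Cantor set $K$. We then remove $K$ by the contact set argument that S.~Dinew and \.Z.~Dinew \cite{DD}, following Caffarelli, Li, and Nirenberg \cite{CLN}, used to solve Chirka's problem. Pucci's inequality takes the place of subharmonicity. The same contact sets dictate how large $K$ must be, see Remark \ref{size}.

The building block is a homogeneous singular solution of the type discovered by Nadirashvili and Vl\u adu\c t \cite{NV}, see also \cite{NTV}. The use of Cartan's cubics, and the idea of recovering an equation from a function whose Hessians have indefinite differences, come from these works. The new step splits one singular point into many, and it can be iterated. It uses saddle functions of low homogeneity, as in Safonov's example \cite{S1}, and exchanges one mode for another, as in the example of Pli\'s \cite{P}.

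\section{Proof of the main result}
Until the last step $n=24$ and $\gamma=\frac1{8n}$. We write $\Vert M\Vert$ for the operator norm, $\lm(M)$ for the largest eigenvalue, and
$$\PP(M)=\Lambda\tr M_+-\tr M_-$$
for Pucci's maximal operator, where $\Lambda\geq1$ will be fixed later. It is subadditive and has Lipschitz constant $n\Lambda$. If $\lm(M)\geq c\Vert M\Vert$ and $\Lambda\geq(n+1)/c$, then $\PP(M)\geq\Vert M\Vert$.

\subsection{Removing a null set}
The first lemma is the argument of \cite{DD,CLN} in the form we need. Related statements appear in \cite{CCKS}.

\begin{lemma}\label{remove}
Let $F$ be continuous and let $K\subseteq\Om$ be closed and of measure zero. If $u\in C(\Om)$ is a subsolution of $\PP(D^2u)=0$ in $\Om$ and of $F(D^2u,z)=0$ in $\Om\setminus K$, then it is a subsolution of the latter equation in $\Om$.
\end{lemma}
\begin{proof}
Let $\varphi$ touch $u$ from above at a point, which we take to be $0$. For small $r$ put $v_r=\varphi+r|z|^2-r^3-u$. Then $v_r\geq0$ on $\partial B_r$, $v_r(0)<0$, and $-\PP(-D^2v_r)\leq C$ in the viscosity sense. By the Alexandrov--Bakelman--Pucci estimate \cite[Theorem 3.2]{CC}, such a function is touched from below by affine functions on a subset of $B_r$ of positive measure. Choose a point $z_r\notin K$ in this subset. Up to an affine function, $\varphi+r|z|^2$ touches $u$ from above at $z_r$. Hence $F(D^2\varphi(z_r)+2rI,z_r)\geq0$, and we let $r\to0$.
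\end{proof}

\subsection{Cartan's cubic}
Consider the Jordan algebra of Hermitian $3\times3$ octonion matrices, with product $\circ$ and scalar product $\langle X,Y\rangle=\tr(X\circ Y)$. We use the following facts \cite[Chapters II--V]{FK}. The scalar product is associative. Every element can be written as $X=\sum_{i=1}^3x_ic_i$, with real eigenvalues $x_i$ and orthonormal idempotents $c_i$ whose sum is $I$. For $i\neq j$ there is an $8$-dimensional subspace, orthogonal to $c_1,c_2,c_3$, on which $X\circ\zeta=\frac12(x_i+x_j)\zeta$. Two elements with nonnegative eigenvalues have nonnegative scalar product.

Let $E\cong\R^{26}$ be the subspace of trace-free elements. On $E$ put
$$P(X)=\tfrac13\tr X^3,\qquad p(X)=P(X)/|X|^2,\qquad G=\nabla p,$$
and let $-\mu(X)$ be the least eigenvalue of $X$.

\begin{lemma}\label{cartan}
For $d\in E$ we have $\mu(d)\geq|d|/\sqrt6$, and $D^2P(d)(\zeta,\zeta)=\mu(d)|\zeta|^2$ on an $8$-dimensional subspace $E(d)\subseteq E$. For $e\neq0$ we have
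$$|G(e)|\leq1/\sqrt6,\qquad\langle G(e),d\rangle\leq\mu(d)/2.$$
\end{lemma}
\begin{proof}
The first inequality holds because the three eigenvalues sum to zero. Since $D^2P(d)(\zeta,\zeta)=2\langle d\circ\zeta,\zeta\rangle$, we may take for $E(d)$ the subspace attached to the two largest eigenvalues of $d$.

By homogeneity let $|e|=1$. Then $e^3=\frac12e+P(e)I$, so
$$G(e)=e^2-\tfrac13I-2P(e)e=\tfrac16I-2Y,\qquad Y=(e^2-\tfrac12I)^2.$$
The eigenvalues of $Y$ are nonnegative, and $\tr Y=\frac14$ because $\tr G(e)=0$. Therefore $|G(e)|^2=4|Y|^2-\frac1{12}\leq\frac16$ and $\langle G(e),d\rangle=-2\langle Y,d\rangle\leq2\mu(d)\tr Y$.
\end{proof}

Fix orthonormal $a_1,a_2,a_3\in E$ and let $V$ be their orthogonal complement. We identify $\R^n$ with $\R a_1\oplus V$ and write $z=xa_1+y$, $r=|y|$. Let $y_1,y_2$ be two orthonormal coordinates on $V$. Put
$$Q(y)=y_1y_2,\qquad Q_3(y)=\langle\nabla P(y),a_3\rangle,\qquad U_0(z)=P(z)|z|^{\gamma-2},$$
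and $\Pi=\{y\in V:y_1=0\}$. The form $D^2Q$ vanishes on $\Pi$. As $\Pi$ has codimension $4$ in $E$,
\begin{equation}\label{count}
E(d)\cap\Pi\text{ contains a unit vector orthogonal to any two given vectors.}
\end{equation}

\subsection{Splitting a singular point}
Let $\eps>0$ be small and let $m$ be a large integer. In this subsection $c,C$, and the constants in $O(\cdot)$, are independent of $\eps$ and $m$.

Put $R_j=\exp(j/\eps)$, so that $R_1\geq1/\eps$, and $L=R_8$. Choose the following functions of $r>0$, each of them a fixed smooth function of $\eps\log r$:
\begin{itemize}
\item $s\in[\frac54,2-\gamma]$, with $s=2-\gamma$ outside $[1,L]$ and $s=\frac54$ on $[R_1,R_7]$;
\item $s_*\in[0,\frac54]$, with $s_*=0$ for $r\leq R_3$ and $s_*=\frac54$ for $r\geq R_4$;
\item $\sigma\in[0,1]$, with $\sigma=1$ for $r\leq R_4$ and $\sigma=0$ for $r\geq R_5$;
\item $\chi\in[0,1]$, with $\chi=0$ outside $[R_2,R_6]$ and $\chi=1$ on $[R_3,R_5]$;
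\item $\chi_*=1-\chi$ for $r\leq R_3$ and $\chi_*=0$ for $r\geq R_3$.
\end{itemize}
Their derivatives of order $j\geq1$ are $O(\eps r^{-j})$. Define $g$ and $h$ by
$$rg'=-sg,\quad g(1)=1,\qquad rh'=-s_*h,\quad h(R_4)=g(R_4).$$
Then $g=r^{\gamma-2}$ for $r\leq1$ and $g=Ar^{\gamma-2}$ for $r\geq L$, where $A=A(\eps)\geq1$. Also $h=g$ on $[R_4,R_7]$, $h\leq g$ on $(0,R_7]$, and $h$ equals a constant $\kappa=\kappa(\eps)$ on $(0,R_3]$.

For $X\in E\setminus\{0\}$ put
$$H(X)=g(|X|)P(X),\qquad e=g(|X|)X.$$
The length of $e$ is a decreasing function of $|X|$. The map $X\mapsto e$ is a diffeomorphism of $E\setminus\{0\}$ whose differential has singular values in $[g/4,g]$. Since $\Vert D^jH\Vert\leq Cg|X|^{3-j}$, the Hessian $D^2H$ is a Lipschitz function of $e$, with constant $C$. For a unit vector $\zeta\perp X$,
\begin{equation}\label{hess}
D^2H(X)(\zeta,\zeta)=D^2P(e)(\zeta,\zeta)-s(|X|)\,p(e).
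\end{equation}
As a function of $e$, the factor $s$ has gradient $O(\eps/|e|)$. We integrate the derivative of $sp$ along the segment from $e'$ to $e$ and use Lemma \ref{cartan}. For small $\eps$ and unit $\zeta\in E(e-e')$ orthogonal to $X$ and $X'$ this gives
\begin{equation}\label{two}
\big(D^2H(X)-D^2H(X')\big)(\zeta,\zeta)\geq\tfrac\gamma2\mu(e-e')-C\eps|e-e'|\geq c|e-e'|.
\end{equation}

Next we need a curve which passes through the origin many times. Put $x_k=k/m$ for $|k|\leq m$. Fix a smooth nondecreasing $\xi_0$ which equals $0$ on $[0,\frac25]$ and $1$ on $[\frac35,1]$. Fix a smooth $\eta_0$ supported in $(\frac14,\frac34)$, with $\eta_0\geq\frac14$ and $\eta_0'=1$ on $[\frac25,\frac35]$. On $[x_k,x_{k+1}]$ let
$$\xi(x)=x_k+\xi_0(mx-k)/m,\qquad\eta(x)=\eta_0(mx-k)/m.$$
For $|x|\geq1$ let $\eta=0$, and let $\xi$ be a fixed smooth odd function which is nonincreasing on $[1,\infty)$, equals $1$ on $[1,2]$ and vanishes on $[3,\infty)$. The functions $\xi,\eta,\xi',\eta'$ are bounded by $C$. The curve $\Gamma=(x-\xi)a_1+\eta a_2$ satisfies $|\Gamma'|\geq1$ and $|\Gamma''|\leq Cm$. Hence, for an absolute $c_0>0$,
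\begin{equation}\label{imm}
|\Gamma(x)-\Gamma(x')|\geq\tfrac12|x-x'|\quad\text{if }|x-x'|\leq c_0/m.
\end{equation}
Moreover $\Gamma(x)=(x-x_k)a_1$ if $|x-x_k|\leq\frac1{4m}$, and $|\Gamma|\geq\frac1{4m}$ outside these intervals.

For $|t|\leq t_0:=c_0\kappa/(8m)$ define
\begin{gather*}
X=y+\big(x-\sigma(r)\xi(x)\big)a_1+\sigma(r)\eta(x)a_2,\\
\tau=\xi(x)h(r)\chi(r),\qquad\nu=\xi(x)h(r)\chi_*(r)+t,\\
\Phi_t(z)=H(X)+\tau Q_3(y)+\nu Q(y).
\end{gather*}
Thus, as $r$ decreases, a term which remembers $\xi(x)$ is switched on, and then the $x$-axis is bent into $\Gamma$. After that the extra term becomes a quadratic form in $y$, and finally it is exchanged for one of rank two. The function $\Phi_t$ is smooth except at the points $x_ka_1$, and
\begin{equation}\label{ends}
\Phi_t(z)=\begin{cases}AU_0(z)+tQ(y)&\text{if }|z|\geq L,\\
U_0(z-x_ka_1)+(\kappa x_k+t)Q(y)&\text{if }|z-x_ka_1|\leq\frac1{4m}.\end{cases}
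\end{equation}

Let $\BB=D^2_y\Phi_t(z)$, a quadratic form on $V$. Primes will denote values at a second pair $(z',t')$, and $\Delta$ the difference of the two values.

\begin{lemma}\label{cell}
If $\eps$ is small enough, independently of $m$, then
$$\lm(\Delta\BB)\geq cD,\qquad\text{where }D=|\Delta e|+|\Delta\tau|+|\Delta\nu|.$$
Moreover $c|e|\leq\lm(\pm\BB|_\Pi)\leq C|e|$.
\end{lemma}
\begin{proof}
We first claim that
\begin{equation}\label{rec}
h(r)|\Delta x|\leq C\big(h(r)|\Delta X|+|\Delta\tau|+|\Delta\nu|\big)\quad\text{if }y=y'.
\end{equation}
For $r\geq R_5$ we have $|\Delta X|=|\Delta x|$. For $R_3\leq r\leq R_5$ we have $\Delta\tau=h\Delta\xi$ and $|\Delta x|\leq|\Delta X|+|\Delta\xi|$. Let $r\leq R_3$, so that $h=\kappa$ and $\Delta X=\Delta\Gamma$. If $|\Delta x|\leq c_0/m$ or $|\Delta\xi|\leq\frac12|\Delta x|$, then $|\Delta X|\geq\frac12|\Delta x|$, by \eqref{imm} in the first case. Otherwise $|\Delta t|\leq2t_0\leq\frac12\kappa|\Delta\xi|$, and
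$$|\Delta\tau+\Delta\nu|=|\kappa\Delta\xi+\Delta t|\geq\tfrac14\kappa|\Delta x|.$$
This proves \eqref{rec}.

Now write
$$\BB=D^2H(X)|_V+\tau N+\nu D^2Q+Z,\qquad N=h^{-1}D^2(hQ_3),$$
where $Z$ collects the terms containing a derivative of $\sigma$, $\chi$ or $\chi_*$. We have $\Vert N\Vert+r\Vert\nabla N\Vert\leq C$. Call $z$ \textit{active} if $|x|\leq3$ and $R_2\leq r\leq R_6$. At other points $\tau$ and $Z$ vanish. For $R_2/2\leq r\leq2R_6$ and all $x,x'$, the bounds on $H$ and on the cut-off functions give $\Vert D_yX\Vert\leq C$ and
\begin{gather}
|\tau|+\Vert Z\Vert+r\big(|\nabla_y\tau|+|\nabla_y\nu|+\Vert\nabla_yZ\Vert\big)\leq Cg(r),\label{err1}\\
\Vert Z(x,y)-Z(x',y)\Vert\leq C\eps h(r)|x-x'|.\label{err2}
\end{gather}
In \eqref{err2} we used that $h=g$ wherever $\sigma'\neq0$.

At an active point $|e|$ is comparable to $rg(r)$, so $\tau$ and $Z$ are $O(\eps|e|)$. Hence $\BB|_\Pi=D^2H(X)|_\Pi+O(\eps|e|)$ at all points. A vector of $V$ orthogonal to $y$ is also orthogonal to $X$. The last assertion of the lemma therefore follows from \eqref{hess} with $\zeta\in E(\pm e)\cap\Pi$, because $\pm p(e)\leq\frac12\mu(\pm e)$.

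For the first assertion put $d=\Delta e+\Delta\tau\,a_3$. This is an orthogonal sum. It suffices to prove
\begin{equation}\label{pair}
\lm(\Delta\BB)\geq c|d|-C\sqrt\eps D,\qquad\lm(\Delta\BB)\geq|\Delta\nu|-C|d|-C\sqrt\eps D,
\end{equation}
since we can then add a small multiple of the second inequality to the first.

\textit{Case 1: at each of the two points which is active, the value of $\sqrt\eps|e|$ is less than $|\Delta e|$.} This includes the case in which neither point is active. At both points $\tau$ and $Z$ are $O(\sqrt\eps|\Delta e|)$. The first inequality in \eqref{pair} follows from \eqref{two} and \eqref{count}. The second holds because $D^2Q$ has eigenvalues $\pm1$ and $D^2H$ is Lipschitz in $e$.

\textit{Case 2: one of the points is active, and there $\sqrt\eps|e|\geq|\Delta e|$.} Then
$$|\Delta y|\leq|\Delta X|\leq C|\Delta e|/g(r)\leq C\sqrt\eps\,r.$$
So $r,r'\in[R_2/2,2R_6]$ and $s(|X|)=s(|X'|)=\frac54$. Along the segment from $e'$ to $e$ the direction stays within $C\sqrt\eps$ of $\hat y=y/r$. By \eqref{err1}, replacing $y'$ with $y$ changes $\tau'$, $\nu'$, $Z'$ and $\tau'N'$ by $O(g(r)|\Delta y|/r)=O(\eps D)$. It changes $g(r)X'$ by $O(D)$. Hence \eqref{rec} gives $h(r)|\Delta x|\leq CD$, and \eqref{err2} gives $\Delta Z=O(\eps D)$. Therefore
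$$\Delta\BB=\big(D^2H(X)-D^2H(X')\big)|_V+\Delta\tau\,N(y)+\Delta\nu\,D^2Q+O(\eps D).$$
This implies the second inequality in \eqref{pair}.

For the first, take a unit vector $\zeta\in E(d)\cap\Pi$ orthogonal to $y$ and $y'$. We have
$$N(y)(\zeta,\zeta)=D^2P(a_3)(\zeta,\zeta)-s_*Q_3(\hat y),\qquad Q_3(\hat y)=\langle G(\hat y),a_3\rangle,$$
and $\Delta p(e)=\langle G(\hat y),\Delta e\rangle+O(\sqrt\eps D)$. With $s=\frac54$ and $\bar d=\Delta e-\Delta\tau\,a_3$, formula \eqref{hess} now yields
$$\Delta\BB(\zeta,\zeta)=\mu(d)-\frac{s+s_*}2\langle G(\hat y),d\rangle-\frac{s-s_*}2\langle G(\hat y),\bar d\rangle+O(\sqrt\eps D).$$
By Lemma \ref{cartan} the first scalar product is at most $\frac12\mu(d)$, and the second is at most $|d|/\sqrt6\leq\mu(d)$. Thus the two subtracted terms total at most $\frac14(3s-s_*)\mu(d)\leq\frac{15}{16}\mu(d)$, and \eqref{pair} follows.
\end{proof}

From now on $\eps$, and hence $A$, $L$ and $\kappa$, are fixed.

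\subsection{A function singular on a Cantor set}
Take $m=q^n$ and $\lambda=m^{-2}$. The integer $q$ is assumed large enough for the finitely many requirements below. Let
$$\mathcal D_0=\{z:L\lambda\leq|X|\leq m/8\}.$$
This is $\overline B_{m/8}$ with the balls $B(x_ka_1,L\lambda)$ removed. On $\mathcal D_0\times[-t_0,t_0]$ we have
\begin{equation}\label{bilip}
|\Delta z|+|\Delta t|\leq C_mD.
\end{equation}
Indeed, $|\Delta y|\leq|\Delta X|\leq C_m|\Delta e|$. As $X,\tau,\nu$ are smooth, \eqref{rec} then bounds $\Delta x$, and the definition of $\nu$ bounds $\Delta t$.

We now move the singular points off the axis. Complete $a_1$ to an orthonormal basis of $\R^n$ and divide $[-1,1]^n$ into $q^n$ equal cubes. Each of the $q$ layers in the $x$ direction contains at least $2q^{n-1}$ of the values $x_k$. So we can choose $f_k\in V$ such that the points $p_k=x_ka_1+f_k$ lie in $[-1,1]^n$ and meet every small cube. Every point of $\overline B_1$ is then within $b=2\sqrt n/q$ of some $p_k$. For small $\delta>0$ put
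$$z_k=x_ka_1+\delta f_k,\qquad\Theta(z)=z+\delta\sum_k\phi(z-x_ka_1)f_k,\qquad\widetilde\Phi_t=\Phi_t\circ\Theta^{-1},$$
where $\phi$ is smooth, equals $1$ on $B_{1/(8m)}$ and is supported in $B_{1/(4m)}$. Regard $Q$ as a function on $\R^n$. The first line of \eqref{ends} still holds for $\widetilde\Phi_t$, and the second becomes
$$\widetilde\Phi_t(z)=U_0(z-z_k)+(\kappa x_k+t)Q(z-z_k)\quad\text{if }|z-z_k|\leq\tfrac1{8m}.$$

Let $\mathcal H(z,t)=(D^2\widetilde\Phi_t)(\Theta(z))$. The difference $\mathcal H-D^2\Phi_t$ is supported in the annuli $\frac1{8m}\leq|z-x_ka_1|\leq\frac1{4m}$, and its $C^1$ norm in $(z,t)$ is at most $C_m\delta$. Recall that $\BB$ is the restriction of $D^2\Phi_t$ to $V$. By Lemma \ref{cell} and \eqref{bilip} we can fix $\delta$ so small that, on $\mathcal D_0\times[-t_0,t_0]$,
\begin{equation}\label{strict}
\lm(\Delta\mathcal H)\geq c_m\Vert\Delta\mathcal H\Vert,\qquad c|e|\leq\lm(\pm\mathcal H|_\Pi)\leq C|e|.
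\end{equation}
Here $c$ and $C$ are still independent of $m$. Below, constants hidden in $\lesssim$ and $\approx$ may depend on $m$ and $\delta$, but not on points or generations.

For a word $I=(k_0,\dots,k_{j-1})$ of \textit{generation} $j$ let $z_I=\sum_i\lambda^iz_{k_i}$. Let $K$ be the set of the corresponding infinite sums. It is a compact null set, contained in $B_{3/2}$ if $\delta$ is small. Put $\rho(z)=\operatorname{dist}(z,K)$. Define $\gamma_1$ and $t_I$ by
$$\lambda^{\gamma_1}=\lambda^\gamma/A,\qquad t_\emptyset=0,\qquad t_{Ik}=A\lambda^{1-\gamma}(t_I+\kappa x_k).$$
Then $\gamma_1\to\gamma$ as $q\to\infty$. Since $\lambda^{1-\gamma}=o(1/m)$, induction gives $|t_I|\leq t_0$. Set $U=0$ on $K$ and
$$U(z)=\lambda^{j(1+\gamma_1)}\widetilde\Phi_{t_I}\Big(\frac{z-z_I}{\lambda^j}\Big)\quad\text{on }\mathcal D_I=z_I+\lambda^j\Theta(\mathcal D_0).$$
The sets $\mathcal D_I$ cover $\overline B_{m/8}\setminus K$. The only overlaps are the annuli
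$$\mathcal D_I\cap\mathcal D_{Ik}=\{L\lambda^{j+1}\leq|z-z_{Ik}|\leq\lambda^j/(8m)\}.$$
There the two definitions agree, by the formulas for $\widetilde\Phi_t$ and the choice of $\gamma_1$ and $t_{Ik}$. So $U$ is continuous, and smooth off $K$.

\begin{lemma}\label{U}
For $z,z'\in B_{m/8}\setminus K$ we have
\begin{gather*}
\lm\big(D^2U(z)-D^2U(z')\big)\gtrsim\Vert D^2U(z)-D^2U(z')\Vert,\\
\lm(\pm D^2U)\approx\Vert D^2U\Vert\approx\rho^{\gamma_1-1},\qquad\Vert D^3U\Vert\lesssim\rho^{\gamma_1-2}.
\end{gather*}
\end{lemma}
\begin{proof}
On $\mathcal D_I$ we have $\rho\approx\lambda^j$, and $D^2U$ is $\lambda^{j(\gamma_1-1)}$ times a value of $\mathcal H$. The second line follows from \eqref{strict} and compactness.

On $\mathcal D_I$ put $S=\lambda^{j(\gamma_1-1)}|e|$, with $e$ evaluated at the corresponding point of $\mathcal D_0$. The definitions agree on the overlaps. The union of the sets $\mathcal D_I$ of generation $j$ is exactly the set on which $S$ belongs to
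$$\lambda^{j(\gamma_1-1)}\big[A(m/8)^{\gamma-1},\,(L\lambda)^{\gamma-1}\big].$$
Two consecutive intervals overlap in an interval whose endpoints have ratio $k_m=(m/8L)^{1-\gamma}$. If $S(z)$ and $S(z')$ differ by a factor of at most $k_m$, then $z$ and $z'$ lie in sets of the same generation, and the first inequality in \eqref{strict} applies. Otherwise we restrict both Hessians to $\Pi$ and use the second part of \eqref{strict}. Since $k_m$ is large, the largest eigenvalue of their difference is at least $\frac c2\max(S(z),S(z'))$. The norm of the difference is $\lesssim\max(S(z),S(z'))$.
\end{proof}

Let $U_j$ be obtained by stopping the construction at generation $j$. That is, inside each ball $B(z_I,L\lambda^j)$ of that generation we use the formula for $U$ with $AU_0+t_IQ$ in place of $\widetilde\Phi_{t_I}$. Then $U_j\to U$ uniformly. By Lemma \ref{U}, the last assertion of Lemma \ref{cell} and the homogeneity of $U_0$, away from the centres $z_I$ we have
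\begin{equation}\label{Uj}
\lm(\pm D^2U_j)\gtrsim\Vert D^2U_j\Vert\gtrsim\max(\rho,\lambda^j)^{\gamma_1-1}.
\end{equation}
At the centres no $C^2$ function touches $U_j$ from either side, because $U_0$ is odd, nonzero and homogeneous of degree $1+\gamma\in(1,2)$.

\subsection{A perturbation which peaks inside}
Put $c_*=16(2b)^{1+\gamma}/(1-\gamma)$ and define $\gamma_2$ by $\lambda^{1+\gamma_2}=c_*\lambda^{1-\gamma}$. As $q=\lambda^{-1/(2n)}$, we have $\gamma_2\to\frac{1+\gamma}{2n}-\gamma$ when $q\to\infty$. So for large $q$
\begin{equation}\label{gap}
\gamma_1+\tfrac1{4n}\leq\gamma_2<1.
\end{equation}

\begin{lemma}\label{w}
There are continuous functions $w_j\to w$, converging uniformly on $\R^n$, with $w\leq2$, $w(0)>0$ and $w(z)<0$ for $|z|\geq1$, such that:
\begin{enumerate}
\item at each $z\in B_2\setminus K$, some smooth function touches $w$ from below, and its Hessian $Y$ at $z$ satisfies $\lm(Y)\gtrsim\Vert Y\Vert$ and $1\lesssim\Vert Y\Vert\lesssim\rho^{\gamma_2-1}$;
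\item at each $z\in B_2$, some smooth function touches $w_j$ from below, and its Hessian at $z$ has norm $\lesssim\max(\rho,\lambda^j)^{\gamma_2-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\psi(z)=-|z|^{1-\gamma}$. Its radial second derivative is positive. Let $\mathcal W$ be the class of continuous functions $W$ with $\psi\leq W\leq2$ and $W=\psi$ outside $B_1$. For $W\in\mathcal W$ put
$$W_k(z)=1-8|z|^2+8|z-p_k|^2+\lambda^{1+\gamma_2}W\Big(\frac{z-p_k}\lambda\Big).$$
The first three terms form an affine function. Let $\mathcal RW=\psi$ outside $\overline B_1$. At $z\in\overline B_1$ let $\mathcal RW(z)$ be the maximum of $\psi(z)$ and of those $W_k(z)$ for which $|z-p_k|\leq2b$.

We have
$$W_k(z)\geq1-8|z|^2+\big(8|z-p_k|^2-c_*|z-p_k|^{1-\gamma}\big),$$
with equality if $|z-p_k|\geq\lambda$. By the choice of $c_*$, the bracket is strictly decreasing in $|z-p_k|\in[0,2b]$. Some $p_k$ is within $b$ of $z$, so an index with $|z-p_k|=2b$ never attains the maximum. Also $W_k=1-8|z|^2+O(b^2)$ when $|z-p_k|\leq2b$, with a constant independent of $q$. For large $q$ it follows that $\mathcal RW=\psi$ near $\partial B_1$ and $\mathcal RW>0$ on $\overline B_{1/4}$.

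Thus $\mathcal R$ maps $\mathcal W$ into itself, and it is a contraction in the uniform norm. At each point $z$ one of two things happens. Either $|z|>\frac14$ and $\psi$ touches $\mathcal RW$ from below, or some $W_k$ with $|z-p_k|<2b$ does.

Let $W^\infty$ be the fixed point of $\mathcal R$ and let $W^0\in\mathcal W$ be smooth. Let $T(xa_1+y)=xa_1+y/\delta$, so that $Tz_k=p_k$. Put
$$w=W^\infty\circ T,\qquad w_j=(\mathcal R^jW^0)\circ T.$$
Apply the above alternative repeatedly to $W^\infty$, starting at $Tz$ with $z\in B_2\setminus K$. After $i$ steps we are at a point $\zeta=T(z-z_I)/\lambda^i$ with $|\zeta|\lesssim1$, so $\rho(z)\lesssim\lambda^i$. Hence the process stops at some generation $i$, with $|\zeta|>\frac14$. Then $w$ is touched from below at $z$ by an affine function plus
$$\lambda^{i(1+\gamma_2)}\psi\big(T(\cdot-z_I)/\lambda^i\big).$$
Its Hessian satisfies $\lm(Y)\approx\Vert Y\Vert\approx\lambda^{i(\gamma_2-1)}$, which proves (1). For $w_j$ the process stops after $i\leq j$ steps, with $W^0$ in place of $\psi$ if $i=j$. This proves (2).
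\end{proof}

\subsection{The equation}
Fix $\Lambda$ so large that $\PP(M)\geq\Vert M\Vert$ for all the matrices $\pm D^2U(z)$, $\pm D^2U_j(z)$, $D^2U(z)-D^2U(z')$, and $Y$ from Lemma \ref{w}(1). Let $\alpha=\frac1{4n+1}=\frac1{97}$ and $\omega(r)=\min(r^\alpha,\frac12)$. Define
$$F(M,z)=\min\Big\{\PP(M),\ \inf_{z'\in B_2\setminus K}\big[\PP(M-D^2U(z'))+\omega(|z-z'|)\Vert M\Vert\big]\Big\}.$$
Each expression in brackets is at least $-n\Lambda\Vert M\Vert$, so $F$ is finite and $F(0,z)=0$. Each of them satisfies \eqref{ell} with $c_F=\frac12$ and $C_F=\Lambda+\frac12$, and \eqref{hol} with $C=1$. The same therefore holds for $F$. By the choice of $\Lambda$,
$$F(D^2U(z),z)=0\quad\text{for }z\in B_2\setminus K.$$

Let $u=U+\theta w$ with a small $\theta>0$. We claim that, for some $c_1>0$, $u$ is a subsolution of $F(D^2u,z)-c_1=0$ in $B_2\setminus K$. Fix $z$, take $Y$ from Lemma \ref{w}(1), and put $M=D^2U(z)+\theta Y$. Every test function touching $u$ from above at $z$ has Hessian at least $M$. Since $\Vert Y\Vert\gtrsim1$, it is enough to show that
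\begin{equation}\label{sub}
F(M,z)\geq\tfrac12\theta\Vert Y\Vert.
\end{equation}
By Lemma \ref{U} and \eqref{gap},
$$\vartheta:=\theta\Vert Y\Vert/\Vert D^2U(z)\Vert\lesssim\theta\rho(z)^{1/(4n)}.$$
For small $\theta$ this gives $\PP(M)\geq\frac12\theta\Vert Y\Vert$ and $\Vert M\Vert\geq\frac12\Vert D^2U(z)\Vert$.

Now consider a point $z'$ in the definition of $F$. We always have
$$\PP(M-D^2U(z'))\geq-n\Lambda\theta\Vert Y\Vert.$$
So if $\omega(|z-z'|)\geq4n\Lambda\vartheta$, the bracket is at least $n\Lambda\theta\Vert Y\Vert$. Otherwise, as $\vartheta$ is small,
$$|z-z'|\leq(4n\Lambda\vartheta)^{4n+1}\lesssim\theta^{4n}\vartheta\rho(z).$$
The bound on $D^3U$ then gives $\Vert D^2U(z)-D^2U(z')\Vert\lesssim\theta^{4n}\cdot\theta\Vert Y\Vert$. For small $\theta$ the bracket is at least $\PP(\theta Y)-\frac12\theta\Vert Y\Vert\geq\frac12\theta\Vert Y\Vert$. This proves \eqref{sub}.

It remains to cross $K$. By \eqref{Uj} and the sentence following it, $\pm U_j$ are subsolutions of Pucci's equation $\PP=0$ in $B_2$. So is $U_j+\theta w_j$, if $\theta$ is small independently of $j$. Indeed, a test function touching it from above also touches $U_j$ plus $\theta$ times the smooth function of Lemma \ref{w}(2). This is impossible at a centre. Elsewhere, by \eqref{Uj} and \eqref{gap}, the added Hessian has norm at most $\Vert D^2U_j\Vert/(n\Lambda)$.

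Subsolutions are stable under uniform limits, so $U$, $-U$ and $u$ are subsolutions of $\PP=0$ in $B_2$. Apply Lemma \ref{remove} to these functions, with the operators $F$, $-F(-M,z)$ and $F-c_1$ respectively. We conclude that in the whole of $B_2$ the function $U$ solves $F=0$, and $u$ is a subsolution of $F-c_1=0$. However,
$$u<U\ \text{ on }\partial B_2,\qquad u(0)>U(0).$$
Thus the comparison principle fails.

To obtain a second solution, define $F_l$ in the same way as $F$, with $\omega(\max(r,1/l))$ in place of $\omega(r)$. Then $F\leq F_l\leq F+l^{-\alpha}\Vert M\Vert$ and $F_l(0,z)=0$. Each $F_l$ has the same ellipticity constants as $F$ and satisfies \eqref{hol} with exponent $1$. By Theorem \ref{ILthm} there is a solution $v_l$ of $F_l=0$ equal to $U$ on $\partial B_2$. Moreover $v_l\geq u$, because $u$ is a subsolution of $F_l=0$. Solutions with fixed ellipticity constants and fixed continuous boundary values are bounded and equicontinuous on $\overline B_2$, see \cite[Proposition 4.14]{CC}. A subsequence therefore converges uniformly to a solution $v$ of $F=0$. It satisfies $v=U$ on $\partial B_2$ and $v(0)\geq u(0)>U(0)$. This proves the theorem for $n=24$.

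For $n>24$ write points as $(z,z'')\in\R^{24}\times\R^{n-24}$, and use the operator $F(M_1,z)+\tr M_2$, where $M_1$ and $M_2$ are the diagonal blocks of $M$. Then $U(z)$ is a solution, and $u(z)-c_1|z''|^2/(2n)$ is a subsolution. For large $R$ the latter lies below $U$ on the boundary of the ellipsoid $\{|z|^2/4+|z''|^2/R^2<1\}$, and it exceeds $U$ at the origin. An affine change of variables turns the ellipsoid into $\Om$ and preserves \eqref{ell} and \eqref{hol} up to constants. The argument of the previous paragraph completes the proof. \qed

\begin{remark}
By Lemmas \ref{remove} and \ref{U}, the function $U$ also solves the uniformly elliptic equation $\inf_{z'}\PP(D^2U-D^2U(z'))=0$, which does not involve $z$. Its singular set is exactly the Cantor set $K$, whose dimension is close to $\frac12$. In the examples of \cite{NV,NTV} the singular set is a point, or a linear subspace once dummy variables are added. See \cite{ASS} for upper bounds on such sets when $F$ is of class $C^1$.
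\end{remark}

\begin{remark}\label{size}
Suppose that a $C^{1,\beta}$ function exceeds its boundary values somewhere, and that at interior points it meets its concave envelope only on $K$. Then its gradient maps $K$ onto a set of positive measure, so $\dim K\geq n\beta$. Contact sets thus limit how regular a perturbation such as $w$ can be, while our argument needs $w$ to vary less than $U$ near $K$. This is the reason for the small value of $\gamma$ and for spreading the points $p_k$ over a cube.
\end{remark}

\begin{remark}
We did not try to optimize $\alpha$. The construction does not cover dimensions below $24$, and it does not determine the critical H\"older exponent. For $n\geq24$ that exponent lies between $\frac1{97}$ and $\frac12$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{ASS} S. Armstrong, L. Silvestre, and C. Smart, \emph{Partial regularity of solutions of fully nonlinear, uniformly elliptic equations}, Comm. Pure Appl. Math. \textbf{65} (2012), 1169--1184.
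\bibitem{CC} L. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Colloquium Publications 43, Amer. Math. Soc., 1995.
\bibitem{CCKS} L. Caffarelli, M. Crandall, M. Kocan, and A. \'Swi\c ech, \emph{On viscosity solutions of fully nonlinear equations with measurable ingredients}, Comm. Pure Appl. Math. \textbf{49} (1996), 365--397.
\bibitem{CLN} L. Caffarelli, Y. Y. Li, and L. Nirenberg, \emph{Some remarks on singular solutions of nonlinear elliptic equations III: viscosity solutions including parabolic operators}, Comm. Pure Appl. Math. \textbf{66} (2013), 109--143.
\bibitem{CKLS} M. Crandall, M. Kocan, P.-L. Lions, and A. \'Swi\c ech, \emph{Existence results for boundary problems for uniformly elliptic and parabolic fully nonlinear equations}, Electron. J. Differential Equations (1999), no. 24.
\bibitem{DD} S. Dinew and \.Z. Dinew, \emph{On a problem of Chirka}, arXiv:2102.01591.
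\bibitem{FK} J. Faraut and A. Kor\'anyi, \emph{Analysis on symmetric cones}, Oxford University Press, 1994.
\bibitem{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations \textbf{83} (1990), 26--78.
\bibitem{J} R. Jensen, \emph{The maximum principle for viscosity solutions of fully nonlinear second order partial differential equations}, Arch. Rational Mech. Anal. \textbf{101} (1988), 1--27.
\bibitem{JS} R. Jensen and A. \'Swi\c ech, \emph{Uniqueness and existence of maximal and minimal solutions of fully nonlinear elliptic PDE}, Commun. Pure Appl. Anal. \textbf{4} (2005), 199--207.
\bibitem{K} N. V. Krylov, \emph{To the theory of viscosity solutions for uniformly elliptic Isaacs equations}, J. Funct. Anal. \textbf{267} (2014), 4321--4340.
\bibitem{N} N. Nadirashvili, \emph{Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators}, Ann. Scuola Norm. Sup. Pisa \textbf{24} (1997), 537--550.
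\bibitem{NTV} N. Nadirashvili, V. Tkachev, and S. Vl\u adu\c t, \emph{Nonlinear elliptic equations and nonassociative algebras}, Math. Surveys Monogr. 200, Amer. Math. Soc., 2014.
\bibitem{NV} N. Nadirashvili and S. Vl\u adu\c t, \emph{Singular viscosity solutions to fully nonlinear elliptic equations}, J. Math. Pures Appl. \textbf{89} (2008), 107--113.
\bibitem{P} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. \textbf{11} (1963), 95--100.
\bibitem{S1} M. Safonov, \emph{Unimprovability of estimates of H\"older constants for solutions of linear elliptic equations with measurable coefficients}, Mat. Sb. \textbf{132} (1987), 275--288.
\bibitem{S2} M. Safonov, \emph{Nonuniqueness for second-order elliptic equations with measurable coefficients}, SIAM J. Math. Anal. \textbf{30} (1999), 879--895.
\end{thebibliography}

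\end{document}
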